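\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,float}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\ops}{ops}
\DeclareMathOperator{\height}{height}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\piece}{piece}
\newcommand{\algbox}[1]{\noindent\fbox{\begin{minipage}{0.97\textwidth}#1\end{minipage}}}

\begin{document}

\title{Near-Optimal Elimination Orderings in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sparse direct solver begins by choosing the order in which to eliminate the variables, and this choice determines its memory and running time. The fast ordering methods, such as minimum degree, have no approximation guarantee. The guarantee for nested dissection degrades polynomially with the maximum degree.

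We give a randomized $m^{1+o(1)}$ time algorithm that orders any symmetric sparsity pattern of size $m$ so that the size of the Cholesky factor, the operation count, and the height of the elimination tree are all within $\log^{O(1)}n$ of optimal. Consequently, every positive definite system can be solved, ordering included, within an $n^{o(1)}$ factor of the cost of elimination under its best ordering. The pattern may also be given implicitly, so $A^{\top}A$ can be ordered in time almost linear in the size of $A$.

The algorithm eliminates many small groups of vertices at once, and uses maximum flows to take back a few of its earlier eliminations. In contrast, we show that on some graphs of constant bandwidth, every exact or $1.1$-approximate min-degree ordering produces $\Omega(n^2)$ non-zeros.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The cost of Gaussian elimination on a sparse symmetric positive definite matrix depends heavily on the pivot order. For an ordering $\pi$, let $c_\pi(v)$ be the number of non-zeros in column $v$ of the Cholesky factor. Up to constants, the memory and the arithmetic used by the factorization are
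\[
\nnz(\pi)=\sum_v c_\pi(v)
\qquad\text{and}\qquad
\ops(\pi)=\sum_v c_\pi(v)^2 .
\]
The number of parallel pivot steps is $\height(\pi)$, the height of the elimination tree. Minimizing $\nnz$ is NP-hard~\cite{Yan81}. An ordering algorithm therefore has two tasks: it should come close to the optimum, and it should not take much longer than the factorization that it prepares.

These tasks have mostly been studied separately. On the side of speed, Fahrbach, Miller, Peng, Sawlani, Wang and Xu~\cite{FMP17} compute an approximate greedy min-degree ordering in nearly-linear time. As they point out, their guarantee concerns each pivot, and says nothing about the size of the resulting factor. On the side of quality, Agrawal, Klein and Ravi~\cite{AKR93} showed that nested dissection approximates $\nnz$ within $O(\sqrt d\log^4 n)$ and $\ops$ within $O(d\log^6 n)$, where $d$ is the maximum degree. These ratios are polynomial in $n$ once some rows of the matrix are dense.

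We accomplish both tasks with one algorithm, for all sparsity patterns. The input may be an explicit graph or, more generally, a list of vertex sets, each standing for a clique. Its size $m$ is the number $n$ of vertices plus the total size of these sets.

\begin{theorem}
\label{thm:main}
There is a randomized algorithm that, given a graph on $n$ vertices as a union of cliques with input size $m$, runs in $m^{1+o(1)}$ time and outputs an ordering $\pi$. With high probability, every ordering $\sigma$ satisfies
\begin{align*}
\nnz(\pi)&\le O(\log^7 n)\cdot\nnz(\sigma),\\
\ops(\pi)&\le O(\log^{11} n)\cdot\ops(\sigma),\\
\height(\pi)&\le O(\log^4 n)\cdot\height(\sigma).
\end{align*}
\end{theorem}

The running time is what makes such a guarantee useful to a solver. The optimal operation count can be as small as $O(m)$, in which case an ordering step that takes $m^{1+\Omega(1)}$ time dominates the whole computation. Theorem~\ref{thm:main} gives a direct method that is almost optimal on every instance.

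\begin{corollary}
\label{cor:solver}
Let $M$ be an $n\times n$ symmetric positive definite matrix, and let $\ops^*$ be the least operation count over all orderings of $M$. With high probability, $Mx=b$ can be solved exactly in $n^{o(1)}\cdot\ops^*$ time, counting arithmetic operations at unit cost and including the time to find the ordering.
\end{corollary}

The implicit input format covers unassembled finite element matrices and partially eliminated graphs. It also covers the matrices $A^{\top}A$ of least squares problems, where each row of $A$ contributes one clique. In these cases the graph can have quadratically more edges than the input has entries. Even its minimum degree cannot be computed in $m^{2-\Omega(1)}$ time under the strong exponential time hypothesis~\cite{FMP17}.

Our second result shows that no implementation of the min-degree rule, and no way of breaking its ties, gives a comparable guarantee.

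\begin{theorem}
\label{thm:greedy}
There are arbitrarily large $n$-vertex graphs of constant degree and bandwidth on which some ordering has $\nnz$ and $\ops$ both $O(n)$, while every $1.1$-approximate greedy min-degree ordering has $\nnz=\Omega(n^2)$ and $\ops=\Omega(n^3)$.
\end{theorem}

These ratios, $\Theta(n)$ and $\Theta(n^2)$, are the worst that any ordering can have.

Theorem~\ref{thm:main} has two limitations. As in~\cite{AKR93}, $\nnz$ counts the original entries together with the fill. We do not approximate the number of fill entries alone, which is a stronger requirement on graphs that are nearly chordal. Also, the result is asymptotic: it relies on almost-linear time maximum flow, and we have not optimized the logarithmic factors.

Section~\ref{sec:prelim} fixes notation and reviews earlier work, and Section~\ref{sec:overview} outlines the algorithm. Theorem~\ref{thm:greedy} is proved in Section~\ref{sec:greedy}. Section~\ref{sec:rounds} gives the top-level algorithm and proves Theorem~\ref{thm:main} from two subroutines, which are developed in Sections~\ref{sec:cells} and~\ref{sec:clusters}.

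\section{Preliminaries}
\label{sec:prelim}

Logarithms are in base $2$, and $n\ge2$. An event holds with high probability if its failure probability can be made $n^{-c}$ for any constant $c$, by adjusting the hidden constants.

\subsection{Elements, Column Counts and Elimination Trees}

The input consists of a set $V$ of $n$ vertices and a family of subsets of $V$, called \emph{elements}. Two vertices are adjacent in $G$ if some element contains both. An explicit graph is the case where all elements have size two. For $C\subseteq V$, we write $N(C)$ for the vertices outside $C$ with a neighbor in $C$, and $N[C]=C\cup N(C)$. Two disjoint sets are \emph{non-adjacent} if no edge joins them.

Fix an ordering $\pi$. Let $D_\pi(v)$ be the connected component containing $v$ in the subgraph induced by $v$ and all earlier vertices, and define
\[
B_\pi(v)=\{v\}\cup N(D_\pi(v)),\qquad c_\pi(v)=|B_\pi(v)|.
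\]
Barring numerical cancellation, $B_\pi(v)$ is the support of column $v$ of the Cholesky factor~\cite{RTL76}. In the \emph{elimination forest}, the parent of $v$ is the earliest vertex of $N(D_\pi(v))$, and $v$ is a root if this set is empty. We count a vertex among its own ancestors and descendants, and we use three standard facts~\cite{Liu90}:
\begin{itemize}
\item $D_\pi(v)$ is the set of descendants of $v$.
\item Every vertex of $B_\pi(v)$ is an ancestor of $v$.
\item If $p$ is the parent of $v$, then $N(D_\pi(v))\subseteq B_\pi(p)$.
\end{itemize}
The height is the largest number of ancestors of any vertex, so $\max_v c_\pi(v)\le\height(\pi)$.

An ordering is \emph{$(1+\epsilon)$-approximate greedy} if each pivot has degree at most $1+\epsilon$ times the minimum degree of the graph left by the previous pivots~\cite{FMP17}.

\subsection{Comparing Orderings}

We compare two orderings through their numbers of long columns. For $t\ge0$, let
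\[
k_\pi(t)=\bigl|\{v: c_\pi(v)>t\}\bigr|
\qquad\text{and}\qquad
h_\pi(t)=\Bigl|\bigcup_{v:\,c_\pi(v)>t}B_\pi(v)\Bigr| .
\]
The first quantity counts the long columns, and the second counts the rows that meet them.

\begin{lemma}
\label{lem:rows}
For every ordering $\sigma$ and every $t\ge0$, we have $h_\sigma(2t)\le 2k_\sigma(t)$.
\end{lemma}

\begin{proof}
The vertices with $c_\sigma>t$ induce a subforest of the elimination forest. Let $Y$ be a tree of this subforest that contains a vertex with $c_\sigma>2t$, and let $y$ be its root. Either $y$ has no parent, or its parent has $c_\sigma\le t$. In both cases $|N(D_\sigma(y))|\le t$.

For $v\in Y$, each vertex of $B_\sigma(v)$ either lies on the path from $v$ to $y$, or is outside $D_\sigma(y)$ and adjacent to $D_\sigma(v)\subseteq D_\sigma(y)$. Hence $B_\sigma(v)\subseteq Y\cup N(D_\sigma(y))$. One of these sets has more than $2t$ vertices, so $|Y|>t$. Their union therefore has at most $|Y|+t\le2|Y|$ vertices. Now sum over all such $Y$.
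\end{proof}

\subsection{Flows and Randomized Tools}

We use two results as black boxes.

\begin{theorem}[\cite{CKL22,BCK23}]
\label{thm:flow}
In a directed network with $m$ arcs and polynomially bounded integer capacities, an integral maximum flow and a minimum cut can be computed deterministically in $m^{1+o(1)}$ time.
\end{theorem}

Several independent networks can be handled in one call by identifying their sources and identifying their sinks.

The \emph{cut-matching game} is played on a set $A$ of even size $a$. In each move, the cut player splits $A$ into two halves, and the opponent answers with an arbitrary perfect matching between them.

\begin{theorem}[Khandekar, Rao and Vazirani~\cite{KRV09}]
\label{thm:krv}
For $a\le n$, the cut player has a randomized strategy that makes $r=O(\log^2n)$ moves in total time $a\log^{O(1)}n$ and achieves the following with high probability in $n$. In the multigraph formed by the $r$ matchings, every $U\subseteq A$ with $|U|\le a/2$ has at least $|U|/2$ edges leaving it.
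\end{theorem}

This is the only use of randomness. Throughout the paper we fix the integers
\begin{equation}
\label{eq:params}
\gamma=12\lceil\log n\rceil+1
\qquad\text{and}\qquad
\psi=64\,r\gamma=O(\log^3 n).
\end{equation}

\subsection{Related Works}

\subsubsection*{Fast Ordering Heuristics}

Widely used descendants of the min-degree rule include multiple minimum degree~\cite{Liu85}, which eliminates an independent set of pivots at once, and AMD~\cite{ADD96}. COLAMD~\cite{DGLN04} orders $A^{\top}A$ without forming it. An exact min-degree ordering can be found in $O(nm)$ time~\cite{CFF21}, and an approximate one in $O(m\epsilon^{-2}\log^5n)$ time~\cite{FMP17}.

Berman and Schnitger~\cite{BS90} showed that on the torus, a bad choice of ties gives min-degree orderings with $\Omega(n^{\log_34})$ fill. The running time lower bounds of~\cite{FMP17,CFF21} also use gadgets that steer the greedy rule into creating large cliques. Theorem~\ref{thm:greedy} is a construction of this general kind.

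\subsubsection*{Approximation Algorithms and Hardness}

Nested dissection~\cite{Geo73,LRT79} recursively orders a balanced separator last. The analysis in~\cite{AKR93} gives the degree-dependent bounds quoted above, a degree-independent ratio of $m^{1/4}\log^{O(1)}n$ for $\nnz$, and a ratio of $O(\log^2n)$ for the height. These are the best published guarantees for general graphs that we know of. Treewidth can be approximated within a polylogarithmic factor in almost-linear time~\cite{BGS21}, but this controls only the longest column.

For the number of fill entries alone, Natanzon, Shamir and Sharan~\cite{NSS00} find a solution of size at most $8\,\mathrm{opt}^2$. Unless $\mathrm P=\mathrm{NP}$, neither the fill nor $\nnz$ has a polynomial time approximation scheme~\cite{CS17}, and the length of the longest column cannot be approximated within any constant~\cite{Bon26}.

\subsubsection*{Separating a Set of Terminals}

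Our cells resemble the protrusions used in kernelization~\cite{BFL16}. The idea of repeatedly replacing a vertex set by a smaller one that separates its members appears in the work of Gupta, Lee, Li, Manurangsi and W{\l}odarczyk~\cite{GLL19} on treewidth deletion. Their pieces contain few terminals. Ours must also have few neighbors, for a threshold that may be polynomial in $n$.

Section~\ref{sec:clusters} is a version of well-linked decomposition~\cite{CKS05} and vertex expander decomposition~\cite{LS22}, implemented with the fake edges of~\cite{CGL20}. We claim no novelty for it, and include a proof to cover implicit inputs. The new ingredients are the way cells are extracted from such a decomposition, and the analysis of the resulting ordering.

\section{Overview}
\label{sec:overview}

The min-degree rule keeps the neighborhood of each eliminated component small, but it never reconsiders a pivot. It may eliminate the few vertices that form the only small separators of the graph. Nested dissection finds such separators, but it does not control how many separator vertices each piece touches. Our algorithm controls neighborhoods directly and is allowed to undo pivots.

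\subsection{Eliminating in Rounds, with Revivals}

We maintain a set $Q$ of \emph{active} vertices, initially $V$.

\begin{definition}
\label{def:round}
A \emph{$\tau$-round} on $Q$ is a family $\mathcal C$ of pairwise disjoint and non-adjacent subsets of $V$, called \emph{cells}, such that every $C\in\mathcal C$ has
\[
|C\cap Q|\le\tau\qquad\text{and}\qquad|N(C)|\le\tau .
\]
The next active set is
\[
Q'=\Bigl(Q\setminus\bigcup_{C\in\mathcal C}C\Bigr)\cup\bigcup_{C\in\mathcal C}N(C).
\]
The round is \emph{successful} if $|Q'|\le\frac34|Q|$.
\end{definition}

A cell may contain any number of inactive vertices, and its boundary may pass through inactive vertices. The latter are \emph{revived}. We run successful rounds until $Q$ is empty, increasing $\tau$ only when necessary, and then sort the vertices by the last round in which they were active.

Reviving a vertex can lengthen the columns of vertices eliminated before it. However, the revived vertex lies in at most one cell from each earlier round, and that cell eliminated at most $\tau$ vertices. Since there are only $O(\log n)$ rounds, the damage is small and never has to be repaired.

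\subsection{Finding a Round with Maximum Flows}

Suppose that some ordering has far fewer than $|Q|$ columns longer than $t$. Its elimination forest then yields a small set $S$ such that each component of $G-S$ touches few active vertices. We would like to use these components as cells, but we do not know $S$. The search is a global problem, because a revived vertex is paid for once and can serve in the boundaries of many cells.

We make the problem local in two steps. First, we delete a small set $X$ so that, in each remaining cluster, the active vertices are hard to separate from one another. In most clusters, the unknown set $S$ must then leave most of the active vertices in a single component.

Second, we look for just one cell in each cluster. It should contain most of the cluster's active vertices, revive few vertices of the cluster, and touch few vertices of $X$. This is a minimum cut problem. The clusters are disjoint, so all of these problems together have size $O(m)$.

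\section{Min-Degree Orderings Can Be Maximally Bad}
\label{sec:greedy}

This section proves Theorem~\ref{thm:greedy}, and is independent of the rest of the paper.

The affine plane over $\mathbb F_{13}$ has $169$ points. Each line has $13$ points, each point lies on $14$ lines, and two distinct points lie on exactly one line. For an integer $L\ge2$, create
\begin{itemize}
\item a \emph{point vertex} $(x,i)$ for each point $x$ and each $1\le i\le L$, and
\item a \emph{joint} $(\ell,i)$ for each line $\ell$ and each $1\le i<L$.
\end{itemize}
For each line $\ell$ and each $1\le i\le L$, put a clique on the vertices $(x,i)$ with $x\in\ell$, together with those of the joints $(\ell,i-1)$ and $(\ell,i)$ that exist. Then $n=\Theta(L)$. Sorting the vertices by their index $i$ gives constant bandwidth, so this ordering has $\nnz$ and $\ops$ both $O(n)$.

Suppose that only joints have been eliminated, and that some joint remains. For each line $\ell$, its remaining joints cut $\{1,\dots,L\}$ into intervals, which we call \emph{blocks}. The current graph is a union of cliques, one for each block. This clique consists of the vertices $(x,i)$ with $x\in\ell$ and $i$ in the block, and the at most two joints that delimit the block. Eliminating a joint merges the two blocks next to it.

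A joint between blocks of lengths $a$ and $b$ has degree between $13(a+b)$ and $13(a+b)+2$. Let $\delta\ge2$ be the least value of $a+b$ over the remaining joints. Note that $\delta$ never decreases. The minimum degree is at most $13\delta+2\le14\delta$, so a $1.1$-approximate greedy pivot has degree at most $15.4\,\delta$. If that pivot is a joint, then
\begin{equation}
\label{eq:merge}
\delta\le a+b\le\tfrac65\,\delta .
\end{equation}

\begin{lemma}
\label{lem:blocks}
If all pivots so far were joints chosen by $1.1$-approximate greedy steps, and some joint remains, then every block has length at least $\delta/10$.
\end{lemma}

\begin{proof}
Let $I$ be a block of length $s$. If $I$ is all of $\{1,\dots,L\}$, then $s\ge\delta$. Otherwise we may assume by symmetry that $I$ has a neighboring block on its right. Let $b_0<b_1<\dots<b_z$ be the successive lengths of this neighbor, from the creation of $I$ until now.

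Either $I$ is an initial block and $b_0=s=1$, or $I$ was created by a merge. In the second case, \eqref{eq:merge} and the monotonicity of $\delta$ show that no block was longer than $\frac65s$ at that time. So $b_0\le\frac65s$ in both cases.

The neighbor grows by absorbing a block of length $g_i=b_{i+1}-b_i$ on its right. Let $\delta_i$ be the value of $\delta$ just before this merge. The joint next to $I$ shows that $\delta_i\le s+b_i$. By \eqref{eq:merge},
\[
b_{i+1}\le\tfrac65(s+b_i),\qquad\text{that is,}\qquad g_i\le\tfrac15(6s+b_i).
\]
Suppose that another merge follows, so $i+2\le z$. Just before merge $i$, the block of length $g_i$ had a right neighbor, and this neighbor is contained in the block absorbed by the next merge. Hence $g_i+g_{i+1}\ge\delta_i\ge\frac56b_{i+1}$. It follows that
\[
\tfrac56\,b_{i+1}\le\tfrac15(12s+2b_{i+1}),
\]
which gives $b_{i+1}<6s$. Thus all of $b_0,\dots,b_{z-1}$ are less than $6s$, and $b_z\le\frac65\cdot7s<9s$. Finally, $\delta\le s+b_z\le10s$.
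\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
We show by induction that all joints are eliminated first. In the situation of Lemma~\ref{lem:blocks}, consider a point vertex $(x,i)$. For each of the $14$ lines through $x$ and each of the $12$ other points $y$ on that line, it has at least $\delta/10$ neighbors of the form $(y,i')$. Its degree is therefore at least $16.8\,\delta>15.4\,\delta$, so it cannot be the next pivot.

Once all joints are gone, the $169L$ point vertices form a clique. Hence $\nnz=\Omega(n^2)$ and $\ops=\Omega(n^3)$.
\end{proof}

\section{From Rounds to an Ordering}
\label{sec:rounds}

We prove a stronger form of Theorem~\ref{thm:main}, which bounds the whole distribution of column counts.

\begin{theorem}
\label{thm:profile}
There are $\alpha=O(\log^4n)$ and $\beta=O(\log^3n)$ such that, with high probability, the output $\pi$ of \textsc{OrderByRounds} satisfies
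\[
k_\pi(\alpha s)\le\beta\,k_\sigma(s)
\qquad\text{and}\qquad
\height(\pi)\le\alpha\max_v c_\sigma(v)
\]
for every ordering $\sigma$ and every $s\ge0$. The algorithm computes $O(\log^6n)$ maximum flows on networks with $O(m)$ arcs, and takes $m\log^{O(1)}n$ additional time.
\end{theorem}

The algorithm, shown in Figure~\ref{fig:main}, calls two subroutines. We state their guarantees here and prove them in the next two sections.

\begin{definition}
A \emph{clustering} for $Q$ consists of a set $X$ with $|X|\le|Q|/12$ and a partition of $V\setminus X$ into pairwise non-adjacent sets, called \emph{clusters}. A cluster $K$ with $a=|K\cap Q|\ge1$ is \emph{linked} if, for every $S\subseteq K$ with $|S|\le a/\psi$, some component of $G[K]-S$ contains at least $3a/4$ vertices of $Q$. The clustering is linked if every cluster that meets $Q$ is linked.
\end{definition}

\begin{theorem}
\label{thm:clusters}
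Given a non-empty set $Q\subseteq V$, \textsc{Cluster} returns a clustering for $Q$ that is linked with high probability. It computes $O(\log^5n)$ maximum flows on networks with $O(m)$ arcs, and takes $m\log^{O(1)}n$ additional time.
\end{theorem}

\begin{theorem}
\label{thm:cells}
Given a non-empty set $Q$, a clustering for $Q$, and an integer $1\le t\le2n$, \textsc{FindCells} returns an $85\psi t$-round on $Q$. It computes one maximum flow on a network with $O(m)$ arcs, and takes $O(m)$ additional time. The round is successful in each of the following cases:
\begin{enumerate}
\item $t\ge n$;
\item the clustering is linked, and $h_\sigma(t)\le|Q|/(8\psi)$ for some ordering $\sigma$.
\end{enumerate}
\end{theorem}

\begin{figure}[H]
\algbox{
$\textsc{OrderByRounds}(G)$

\underline{Input}: a graph $G$, given by its elements.

\underline{Output}: an elimination ordering.
\begin{enumerate}
\item Set $Q_0\leftarrow V$, $t\leftarrow1$ and $j\leftarrow0$.
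\item While $Q_j\ne\emptyset$:
\begin{enumerate}
\item Compute a clustering for $Q_j$ using \textsc{Cluster}.
\item Run \textsc{FindCells} on $Q_j$ and this clustering, with parameter $t$. As long as the round is not successful, double $t$ and run \textsc{FindCells} again.
\item Set $t_j\leftarrow t$, let $Q_{j+1}$ be the next active set of the successful round, and increase $j$.
\end{enumerate}
\item Set $\rank(v)\leftarrow\max\{j: v\in Q_j\}$ for each vertex $v$.
\item Output the vertices in non-decreasing order of rank, breaking ties arbitrarily.
\end{enumerate}}
\caption{The ordering algorithm.}
\label{fig:main}
\end{figure}

By the first case of Theorem~\ref{thm:cells}, $t$ never exceeds $2n$. Let $R$ be the number of rounds, so that $Q_R=\emptyset$ and $R\le1+\log_{4/3}n$. Write
\[
\tau_j=85\psi t_j\qquad\text{and}\qquad\Lambda_i=\sum_{j<i}\tau_j .
\]
A vertex $v$ of rank $j$ belongs to $Q_j\setminus Q_{j+1}$. It therefore lies in a cell of round $j$, which we denote by $\cell(v)$.

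\begin{lemma}
\label{lem:ancestors}
Every vertex $v$ satisfies $D_\pi(v)\subseteq\cell(v)$, and has at most $\tau_j$ ancestors of rank $j$ for each $j$. In particular, $\height(\pi)\le\Lambda_R$.
\end{lemma}

\begin{proof}
The neighbors of $\cell(v)$ are active in the round after round $\rank(v)$, so they have larger rank than $v$. The connected set $D_\pi(v)$ contains $v$ and avoids these neighbors, so it stays inside $\cell(v)$.

If $u$ is the highest ancestor of $v$ that has rank $j$, then all ancestors of rank $j$ lie in $D_\pi(u)\cap Q_j\subseteq\cell(u)\cap Q_j$. This set has at most $\tau_j$ vertices.
\end{proof}

The next lemma bounds the effect of the revivals.

\begin{lemma}
\label{lem:tail}
For every $0\le i\le R$, we have $k_\pi(3\Lambda_i)\le8|Q_i|$.
\end{lemma}

\begin{proof}
The case $i=0$ is trivial, so let $i\ge1$. Let $F$ be the set of vertices of rank at least $i$. Since all rounds are successful, $|F|\le\sum_{j\ge i}|Q_j|\le4|Q_i|$.

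Let $v$ have rank $j<i$. By Lemma~\ref{lem:ancestors}, $B_\pi(v)\subseteq N[\cell(v)]$. This column has at most $\Lambda_i$ vertices of rank less than $i$, since they are ancestors of $v$. It has at most $\tau_j\le\Lambda_i$ vertices in $N(\cell(v))$. All its other vertices lie in $F\cap\cell(v)$. Hence $c_\pi(v)>3\Lambda_i$ implies $|F\cap\cell(v)|>\Lambda_i$.

The cells of round $j$ are disjoint, so at most $|F|/\Lambda_i$ of them contain more than $\Lambda_i$ vertices of $F$. Each contains at most $\tau_j$ vertices of rank $j$. Therefore the number of vertices outside $F$ with $c_\pi>3\Lambda_i$ is at most
\[
\sum_{j<i}\tau_j\cdot\frac{|F|}{\Lambda_i}=|F| .
\]
Adding the vertices of $F$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
There are $O(\log n)$ calls to \textsc{Cluster}. There are also $O(\log n)$ calls to \textsc{FindCells}, since each one either ends a round or doubles $t$. This gives the running time.

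With high probability all the clusterings are linked, and we assume that they are. Set $\alpha=1020\,\psi\,(1+\log_{4/3}n)$ and $\beta=128\,\psi$, and fix $\sigma$ and $s$. If $s<1$, then $k_\sigma(s)=n$ and the first inequality is trivial. So let $s\ge1$.

The values $t_j$ are non-decreasing. Let $i$ be the number of rounds with $t_j\le4s$. Then
\[
3\Lambda_i\le3\cdot R\cdot85\psi\cdot4s\le\alpha s .
\]
We claim that
\begin{equation}
\label{eq:active}
|Q_i|\le16\,\psi\,k_\sigma(s).
\end{equation}
This is clear if $i=R$. Otherwise $t_i>4s$, so \textsc{FindCells} failed with parameter $t_i/2>2s$ in some round $j\le i$. By the second case of Theorem~\ref{thm:cells} and Lemma~\ref{lem:rows},
\[
\frac{|Q_i|}{8\psi}\le\frac{|Q_j|}{8\psi}<h_\sigma(t_i/2)\le h_\sigma(2s)\le2k_\sigma(s),
\]
which proves \eqref{eq:active}. Lemma~\ref{lem:tail} now gives $k_\pi(\alpha s)\le8|Q_i|\le\beta k_\sigma(s)$.

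For the height, take $s=\max_vc_\sigma(v)$. Then $k_\sigma(s)=0$, so \eqref{eq:active} forces $i=R$. By Lemma~\ref{lem:ancestors}, $\height(\pi)\le\Lambda_R\le\alpha s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For every $p\ge1$ and every ordering $\sigma$, Theorem~\ref{thm:profile} gives
\[
\sum_vc_\pi(v)^p
=\alpha^p\int_0^\infty p\,s^{p-1}k_\pi(\alpha s)\,ds
\le\alpha^p\beta\int_0^\infty p\,s^{p-1}k_\sigma(s)\,ds
=\alpha^p\beta\sum_vc_\sigma(v)^p .
\]
The cases $p=1$ and $p=2$ are the bounds on $\nnz$ and $\ops$. The bound on the height follows from $\max_vc_\sigma(v)\le\height(\sigma)$, and the running time follows from Theorem~\ref{thm:flow}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solver}]
The explicit pattern of $M$ has size $m=O(n^2)$. Also $m=O(\ops^*)$, since the factor has an entry for every edge and every vertex. Finding $\pi$ thus takes $n^{o(1)}\ops^*$ time. The symbolic factorization, the square-root-free numerical factorization, and the triangular solves then take $O(\ops(\pi))$ time~\cite{GL81}.
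\end{proof}

\section{Finding the Cells of a Round}
\label{sec:cells}

This section proves Theorem~\ref{thm:cells}. We first extract a separator from an arbitrary ordering. The separator is used only in the analysis.

\subsection{Separators from an Elimination Forest}

\begin{lemma}
\label{lem:structure}
For every ordering $\sigma$, every $W\subseteq V$, and all $t,\lambda\ge1$, there is a set $S$ with
\[
|S|\le h_\sigma(t)+\frac{t\,|W|}{\lambda}
\]
such that every component $D$ of $G-S$ satisfies $|N[D]\cap W|\le\lambda+t$.
\end{lemma}

\begin{proof}
Process the elimination forest of $\sigma$ from the leaves upward. Let $\piece(v)$ consist of $v$ and the pieces of its unmarked children. Mark $v$ if $c_\sigma(v)>t$ or $|\piece(v)\cap W|\ge\lambda$. Let $S$ be the union of the sets $B_\sigma(v)$ over all marked $v$.

The marked vertices with $c_\sigma>t$ contribute at most $h_\sigma(t)$ vertices to $S$. The pieces of marked vertices are disjoint, so at most $|W|/\lambda$ other vertices are marked. Each of these contributes at most $t$ vertices. This proves the bound on $|S|$.

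Let $D$ be a component of $G-S$, and let $u$ be its last vertex in $\sigma$. Then $D\subseteq D_\sigma(u)$. The vertex $u$ is unmarked because $u\notin S$. We claim that
\[
N[D]\subseteq\piece(u)\cup N(D_\sigma(u)).
\]
If not, some $y\in N[D]$ lies in $D_\sigma(u)\setminus\piece(u)$. Then $y\in D_\sigma(z)$ for a marked proper descendant $z$ of $u$. Take a path from $y$ to $u$ whose vertices after $y$ all lie in $D$. Its first vertex outside $D_\sigma(z)$ lies both in $D$ and in $N(D_\sigma(z))\subseteq S$, which is a contradiction.

Since $u$ is unmarked, $|\piece(u)\cap W|<\lambda$ and $|N(D_\sigma(u))|<t$. The lemma follows.
\end{proof}

\subsection{One Minimum Cut per Cluster}

Let $\mu=17\psi t$. For a cluster $K$ with $a=|K\cap Q|$, and for $C\subseteq K$, define
\[
f_K(C)=\bigl|(K\cap Q)\setminus C\bigr|+\bigl|N(C)\cap K\bigr|+\frac{a}{8\mu}\,\bigl|N(C)\cap X\bigr| .
\]
Clusters are non-adjacent, so $N(C)\subseteq K\cup X$. The procedure is given in Figure~\ref{fig:cells}.

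\begin{figure}[H]
\algbox{
\textsc{FindCells}

\underline{Input}: a set $Q$, a clustering for $Q$ with deleted set $X$, and a parameter $t$.

\underline{Output}: a family of cells.
\begin{enumerate}
\item For each cluster $K$ whose number $a$ of active vertices satisfies $1\le a\le2\mu$:
\begin{enumerate}
\item Find a set $C_K\subseteq K$ that minimizes $f_K$.
\item \emph{Accept} $K$ if $f_K(C_K)\le a/2$.
\end{enumerate}
\item Return the sets $C_K$ of the accepted clusters.
\end{enumerate}}
\caption{Choosing at most one cell in each cluster.}
\label{fig:cells}
\end{figure}

\begin{lemma}
\label{lem:closure}
All the sets $C_K$ can be found with one maximum flow computation on a network with $O(m)$ arcs.
\end{lemma}

\begin{proof}
For a cluster $K$, introduce $0/1$ variables $y_v$ for $v\in K$, $y_e$ for each element $e$ that meets $K$, and $z_w$ for $w\in N[K]$. Impose the constraints
\[
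y_v\le z_v\quad(v\in K),\qquad
y_v\le y_e\quad(v\in e\cap K),\qquad
y_e\le z_w\quad(w\in e),
\]
and minimize
\[
\sum_{v\in K\cap Q}(1-y_v)+\sum_{v\in K}(z_v-y_v)+\frac{a}{8\mu}\sum_{w\in N(K)}z_w .
\]
Once $C=\{v:y_v=1\}$ is fixed, the best choice of $z$ is the indicator vector of $N[C]$, and the objective then equals $f_K(C)$.

Minimizing a linear function under such implications is a minimum-weight closure problem. It reduces to a minimum cut in a network with one arc for each variable and each constraint~\cite{Pic76}. After multiplying by $8\mu$, the weights are polynomially bounded integers. Each element meets at most one cluster, so the networks have $O(m)$ arcs in total.
\end{proof}

\begin{lemma}
\label{lem:valid}
The output of \textsc{FindCells} is an $85\psi t$-round on $Q$. It is successful if the accepted clusters contain at least $\frac23|Q|$ active vertices.
\end{lemma}

\begin{proof}
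The cells lie in different clusters, so they are disjoint and non-adjacent. Let $K$ be accepted and write $C=C_K$. Then $|C\cap Q|\le a\le2\mu$. From $f_K(C)\le a/2$ we get $|N(C)\cap K|\le a/2\le\mu$ and $|N(C)\cap X|\le4\mu$. Hence $|N(C)|\le5\mu=85\psi t$.

The same inequality gives $|C\cap Q|-|N(C)\cap K|\ge a/2$. Summing over the accepted clusters, and counting each vertex of $X$ once, we obtain
\[
|Q'|\le|Q|+|X|-\frac12\sum_{K\text{ accepted}}|K\cap Q|
\le\Bigl(1+\frac1{12}-\frac13\Bigr)|Q|=\frac34|Q| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cells}]
By Lemmas~\ref{lem:closure} and~\ref{lem:valid}, it suffices to show in both cases that the accepted clusters contain at least $\frac23|Q|$ active vertices.

If $t\ge n$, then every cluster has $a\le2\mu$ and $f_K(K)\le a/8$. So every cluster that meets $Q$ is accepted, and these clusters contain at least $\frac{11}{12}|Q|$ active vertices.

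Now suppose that the clustering is linked and $h_\sigma(t)\le|Q|/(8\psi)$. Apply Lemma~\ref{lem:structure} with $W=Q\cup X$ and $\lambda=16\psi t$. Since $|W|\le2|Q|$, we get a set $S$ with
\[
|S|\le\frac{|Q|}{8\psi}+\frac{2t|Q|}{16\psi t}=\frac{|Q|}{4\psi}
\]
such that every component $D$ of $G-S$ has $|N[D]\cap W|\le\lambda+t\le\mu$.

Call a cluster $K$ \emph{good} if $a=|K\cap Q|\ge1$ and $|S\cap K|\le a/\psi$. The other clusters contain at most $\psi|S|\le|Q|/4$ active vertices, and $X$ contains at most $|Q|/12$. So the good clusters contain at least $\frac23|Q|$ active vertices. We show that each good cluster $K$ is accepted.

Since $K$ is linked, some component $C$ of $G[K]-S$ contains at least $3a/4$ active vertices. The set $C$ lies inside one component of $G-S$, so $|N[C]\cap W|\le\mu$. This gives both $a\le\frac43\mu$ and $|N(C)\cap X|\le\mu$. Moreover, $N(C)\cap K\subseteq S\cap K$. Therefore
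\[
f_K(C)\le\frac a4+\frac a\psi+\frac a8\le\frac a2 ,
\]
and $K$ is accepted.
\end{proof}

\section{Partitioning into Linked Clusters}
\label{sec:clusters}

It remains to prove Theorem~\ref{thm:clusters}. Recall $r$ from Theorem~\ref{thm:krv} and $\gamma,\psi$ from \eqref{eq:params}, and set $\eta=1/(64r)$.

Let $K$ be a connected set, and let $A_1,A_2\subseteq K$ be disjoint sets of equal size. We use the following \emph{routing network}.
\begin{itemize}
\item Each $v\in K$ becomes an arc $v^-\to v^+$ of capacity $\gamma$.
\item Each element $e$ that meets $K$ becomes a node, with arcs $v^+\to e$ and $e\to v^-$ of capacity $n$ for all $v\in e\cap K$.
\item The source has an arc of capacity $1$ to $v^-$ for each $v\in A_1$.
\item The sink has an arc of capacity $1$ from $v^+$ for each $v\in A_2$.
\end{itemize}
An integral flow decomposes into walks in $G[K]$ that match vertices of $A_1$ to distinct vertices of $A_2$. Each vertex lies on at most $\gamma$ of these walks. The procedure is given in Figure~\ref{fig:cluster}.

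\begin{figure}[H]
\algbox{
$\textsc{Cluster}(Q)$

Set $X\leftarrow\emptyset$, and process each connected component of $G$. To process a connected set $K$:
\begin{enumerate}
\item If $|K\cap Q|<\psi$, output $K$ as a cluster and stop processing $K$.
\item Let $A=K\cap Q$, dropping one vertex if necessary so that $a=|A|$ is even.
\item Play the cut-matching game on $A$. When the cut player chooses halves $A_1$ and $A_2$, compute a maximum flow in the routing network.
\begin{enumerate}
\item If its value is at least $a/2-\eta a$, answer with the matching given by the flow, completed by at most $\eta a$ arbitrary \emph{fake} edges.
\item Otherwise, let $S$ be the set of vertices $v$ whose arcs $v^-\to v^+$ lie in a minimum cut. Abandon the game, add $S$ to $X$, and process each component of $G[K]-S$.
\end{enumerate}
\item If all $r$ moves were answered, output $K$ as a cluster.
\end{enumerate}}
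\caption{Partitioning into linked clusters.}
\label{fig:cluster}
\end{figure}

\begin{lemma}
\label{lem:cut}
In Step 3(b), the set $K\setminus S$ can be split into two non-adjacent sides, each containing more than $\eta a+(\gamma-1)|S|$ vertices of $Q$.
\end{lemma}

\begin{proof}
The minimum cut has value less than $n$. It therefore consists of the arcs of $S$, the source arcs of some $A_1'\subseteq A_1$, and the sink arcs of some $A_2'\subseteq A_2$, where
\[
|A_1'|+|A_2'|+\gamma|S|<a/2-\eta a .
\]
No component of $G[K]-S$ meets both $A_1\setminus A_1'$ and $A_2\setminus A_2'$. Let the first side be the union of the components that meet $A_1\setminus A_1'$, and let the second side be the rest. Side $i$ contains $A_i\setminus(A_i'\cup S)$, which has at least $a/2-|A_i'|-|S|>\eta a+(\gamma-1)|S|$ vertices.
\end{proof}

\begin{lemma}
\label{lem:linked}
Every cluster output in Step 1 that meets $Q$ is linked. A cluster output in Step 4 is linked whenever its matchings satisfy the conclusion of Theorem~\ref{thm:krv}.
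\end{lemma}

\begin{proof}
In Step 1, the only set $S$ to consider is the empty set, and $K$ is connected.

In Step 4, let $S\subseteq K$ have size at most $|K\cap Q|/\psi\le2a/\psi$. Call a matching edge \emph{broken} if it is fake or its walk meets $S$. The number of broken edges is at most
\[
r\bigl(\eta a+\gamma|S|\bigr)\le\frac a{64}+\frac a{32}<\frac a{16}.
\]
Partition $A$ into classes according to the components of $G[K]-S$, with each vertex of $A\cap S$ in a class of its own. Every matching edge between different classes is broken.

Suppose that every class has at most $7a/8$ vertices. Then some union $U$ of classes has $a/8\le|U|\le a/2$. Indeed, if some class has at least $a/8$ vertices, take that class or its complement, and otherwise add classes one at a time until the size reaches $a/8$. At least $a/16$ matching edges leave $U$, and all of them are broken. This is a contradiction.

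So some component of $G[K]-S$ contains more than $\frac78a\ge\frac78(|K\cap Q|-1)\ge\frac34|K\cap Q|$ active vertices. The last inequality uses $|K\cap Q|\ge\psi\ge7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clusters}]
By construction, the clusters partition $V\setminus X$ and are pairwise non-adjacent.

To bound $|X|$, charge each set $S$ from Step 3(b) equally to the active vertices on the side that has fewer of them. By Lemma~\ref{lem:cut}, each of these vertices is charged at most $1/(\gamma-1)$. It then moves to a set with at most half as many active vertices as $K$, so it is charged at most $\log n$ times. Hence
\[
|X|\le\frac{|Q|\log n}{\gamma-1}\le\frac{|Q|}{12}.
\]

Every abandoned game separates two active vertices, so $O(n)$ games are played in total. Each game uses fresh randomness. By Theorem~\ref{thm:krv}, Lemma~\ref{lem:linked} and a union bound, the clustering is linked with high probability.

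By Lemma~\ref{lem:cut}, each recursive call has at most a $1-\eta/2$ fraction of the active vertices of its parent. The recursion depth is therefore $O(\eta^{-1}\log n)=O(\log^3n)$. The sets processed at any one depth are disjoint and non-adjacent, so each element meets at most one of them, and their routing networks have $O(m)$ arcs in total. We play all games at this depth in parallel, with one maximum flow computation per move. This makes $O(r\log^3n)=O(\log^5n)$ computations overall.

Finally, the walks of one flow have total length $O(\gamma|K|)$, so they can be traced directly. Connected components are found by searching the vertex--element incidence graph. The remaining work is therefore $m\log^{O(1)}n$.
\end{proof}

\end{document}
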